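\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\sF}{\mathscr F}
\newcommand{\cs}{\mathsf c}
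\newcommand{\sA}{\mathsf A}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm d}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\title{Exponential scalar mixing for the 2D stochastic Navier--Stokes equations without hypoellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the 2D Navier--Stokes equations with white noise on a finite set of Fourier modes mix passive scalars exponentially fast, from every initial velocity, if and only if the modes are not collinear. The rate is uniform in the diffusivity and in an additional deterministic force. A single Brownian motion with a suitable two-mode profile is also enough. The velocity may have several invariant measures. In place of its ergodicity we use a coupling that acts only along the directions reached by the noise.
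\end{abstract}

\section{Introduction}

We study the stochastic Navier--Stokes equations on $\T^2=\R^2/(2\pi\Z)^2$, in vorticity form,
\begin{equation}\label{eq:sns}
\dif\omega_t=(\nu\Delta\omega_t-u_t\cdot\nabla\omega_t+f_t)\,\dif t+\sum_{j=1}^m g_j\,\dif W^j_t,\qquad u_t=\nabla^\perp\Delta^{-1}\omega_t,
\end{equation}
together with a passive scalar of diffusivity $\kappa\in[0,1]$,
\begin{equation}\label{eq:scalar}
\partial_t\varphi_t+u_t\cdot\nabla\varphi_t=\kappa\Delta\varphi_t .
\end{equation}
Here $\nu>0$, the $W^j$ are independent standard Brownian motions, and the $g_j$ are real trigonometric polynomials. The functions $\omega,f,g_j,\varphi$ all have mean zero. For the deterministic force, we fix any numbers $N_0,C_0,C_1,\ldots\ge0$ and take $f$ in the class $\sF$ of smooth functions on $[0,\infty)\times\T^2$ with Fourier support in $\{|k|\le N_0\}$ and $|\partial_t^nf|\le C_n$ for all $n$. Constants may depend on $\nu$, the $g_j$ and $\sF$.

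A \emph{plane wave} with wavevector $k\in\Z^2\setminus\{0\}$ is a function $c\cos(k\cdot x+\theta)$ with $c\neq0$.

\begin{assumption}\label{asmp}
The space $G:=\operatorname{span}\{g_1,\dots,g_m\}$ contains either
\begin{enumerate}
\item[(A)] two plane waves whose wavevectors are not parallel, or
\item[(B)] the sum of two plane waves whose wavevectors are not parallel, not orthogonal, and not of the same length.
\end{enumerate}
\end{assumption}

\begin{theorem}[Exponential mixing]\label{thm:main}
Under Assumption~\ref{asmp} there are $\delta\in(0,1)$ and $\gamma,\eta,C>0$ such that, for all $\kappa\in[0,1]$, $f\in\sF$, $\omega_0\in L^2$ and $\varphi_0\in H^{-\delta}$,
\begin{equation}\label{eq:main1}
\E\sup_{t\ge0}e^{\gamma t}\|\varphi_t\|_{H^{-\delta}}^2\le Ce^{\eta\|\omega_0\|_{L^2}^2}\|\varphi_0\|_{H^{-\delta}}^2 .
\end{equation}
Moreover, for each $p>0$ there is $C(p)$, independent of $\kappa,f,\omega_0,\varphi_0$, and a random variable $K$ with $\E K^p\le C(p)$, such that almost surely, for all $t\geq 0$,
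\begin{equation}\label{eq:main2}
\|\varphi_t\|_{H^{-1}}\le Ke^{-t/C(p)}\big(\|u_0\|_{H^1}^{1/p}+1\big)\|\varphi_0\|_{L^2}.
\end{equation}
\end{theorem}

Cooperman and Rowan \cite[Theorem 1.2]{CR} proved \eqref{eq:main2} for $\kappa=0$, $f=0$ and the noise
\begin{equation}\label{eq:fourier-noise}
\sum_{k\in F}c_ke_k\,\dif W^k_t,\qquad c_k\neq0,
\end{equation}
where $e_k=\sin(k\cdot x)$ if $k$ is lexicographically positive and $e_k=\cos(k\cdot x)$ otherwise. They assume the hypoellipticity condition of Hairer and Mattingly \cite{HM06}: the finite set $F$ is symmetric, generates $\Z^2$, and contains vectors of two different lengths. All three requirements can be dropped, and what is left is necessary.

\begin{corollary}[Classification of the mixing sets of modes]\label{cor:class}
Let $F\subseteq\Z^2\setminus\{0\}$ be any finite set, and consider \eqref{eq:sns} with $f=0$ and the noise \eqref{eq:fourier-noise}. If $F$ is not contained in a line through the origin, then the conclusions of Theorem~\ref{thm:main} hold. Otherwise, for $\omega_0=0$ and $\kappa=0$, equation \eqref{eq:scalar} has a nonzero solution that is independent of time.
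\end{corollary}

\begin{proof}
In the first case (A) holds. If $F\subseteq\R k$ with $k\in\Z^2\setminus\{0\}$ and $\omega_0=0$, then $u_t$ is a shear parallel to $k^\perp$, and $\cos(k\cdot x)$ is such a solution.
\end{proof}

For example, the two real modes $F=\{(1,2),(2,1)\}$ mix at every viscosity, although at small viscosity the velocity has more than one ergodic invariant measure \cite[Theorem A]{LLS}. Case (B) shows that one Brownian motion is enough: the noise $(\cos x_1+\cos(x_1+x_2))\,\dif W_t$ mixes. In both cases the noise may be arbitrarily weak compared with $f$.

Write $\cU_t$ for the solution operator of \eqref{eq:scalar}. The usual consequences of \eqref{eq:main1} follow.

\begin{corollary}[Universal mixing and enhanced dissipation]\label{cor:ed}
In the setting of Theorem~\ref{thm:main}, we have
$\E\sup_{t\geq0} e^{\gamma t/2}\|\cU_t\|^2_{H^1\to H^{-1}}\le Ce^{\eta\|\omega_0\|_{L^2}^2}$. For $\kappa>0$ and $t\ge1$,
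\[
\E\|\varphi_t\|_{L^2}^2\le C\kappa^{-\delta}e^{-\gamma t}e^{\eta\|\omega_0\|_{L^2}^2}\|\varphi_0\|^2_{H^{-\delta}}.
\]
\end{corollary}

The proof uses compactness, and gives no information on how $\gamma$ depends on $\nu$. We do not classify the mixing noises beyond those of the form \eqref{eq:fourier-noise}. Assumption~\ref{asmp} is used only to prove Proposition~\ref{prop:nondeg}, so Theorem~\ref{thm:main} holds whenever the conclusion of that proposition does.

\subsection{Background}

Dolgopyat, Kaloshin and Koralov \cite{DKK} deduced almost sure mixing for stochastic flows from exponential ergodicity of the two-point motion. Bedrossian, Blumenthal and Punshon-Smith carried this over to the Navier--Stokes equations with noise on all high modes, proving Lagrangian chaos \cite{BBPSa}, exponential mixing \cite{BBPSb} and its uniformity in $\kappa$ \cite{BBPSc}. The closest result to ours is that of Cooperman and Rowan \cite{CR}, who reached finitely many modes through the theory of Hairer and Mattingly \cite{HM06,HM11}. See \cite{NZZ,CZ} for Lagrangian chaos under other degenerate noises. In all of these works on the Navier--Stokes equations, the velocity is uniquely ergodic.

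Estimates from $H^{-\delta}$ to $H^{-\delta}$ were introduced by Bedrossian, Flynn and Punshon-Smith \cite{BFPS}. For independent random diffeomorphisms, DeWitt and Dolgopyat \cite{DD} showed that expansion on average gives an essential spectral gap, which turns qualitative mixing into exponential mixing. Section~\ref{s:mixing} follows this scheme. Agresti, Cooperman and Flynn \cite{ACF} showed that such estimates survive small perturbations, including small diffusion and a slight mollification of the noise in time. The form of \eqref{eq:main1} and its uniformity in $\kappa$ are thus known phenomena. What is new here is the class of forcings.

Without the Hairer--Mattingly condition, uniqueness of the invariant measure can fail. This was shown by Hairer and Stacy \cite{HS} for Galerkin truncations, and by Liu, Liu and Shi \cite{LLS} for the full equations forced on any single shell $|k|=R>1$. The two-point process is then not uniquely ergodic, so no Harris theorem can apply to it. The asymptotic strong Feller property fails as well \cite[Section 1.4]{LLS}.

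\subsection{Sketch of the main contributions}

We show that Lagrangian chaos and qualitative mixing hold over \emph{every} stationary measure, without identifying these measures. A Krylov--Bogolyubov argument then makes both statements uniform in the initial data. There are two new ingredients.

The first is a coupling that needs no hypoellipticity. A small change of the noise on $[0,1]$ can be cancelled, at any prescribed exponential rate, by a nonsingular change of the later noise. The linearized version of this statement follows from the multiplicative ergodic theorem. The difficulty is that nonlinear errors might excite unstable directions which the noise cannot reach. We use analyticity to show that almost surely they do not. The two coupled fluids converge to each other, while their flow maps differ in the limit by a diffeomorphism of $\T^2$. We use these diffeomorphisms much as holonomies are used for skew products over hyperbolic systems \cite{Brin,AV}.

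The second is a relative H\"ormander condition: the noise can move the Jacobian of the flow at a point while barely moving the fluid. When the two wavevectors have different lengths, we read this off from the singularity that the tracer creates in the adjoint equation. When they have equal lengths, their interaction creates no new modes. We then compare growth rates along a shear. The Lagrangian part of the relevant bracket grows quadratically, and its Eulerian part grows more slowly, up to a term of finite rank.

\section{Overview and notation}

\subsection{Setting and notation}

The space $H^r$ consists of mean-zero functions, with norm $\||\nabla|^r\cdot\|_{L^2}$. An unmarked norm of a function is the $L^2$ norm, and $\langle h,h'\rangle=\int hh'$. We put $k^\perp=(-k_2,k_1)$ and
\[
\sigma_h:=\nabla^\perp\Delta^{-1}h,\qquad B(h,h'):=-\sigma_h\cdot\nabla h'-\sigma_{h'}\cdot\nabla h .
\]
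Equation \eqref{eq:sns} is solved for each continuous path $W$, since $\bar\omega_t:=\omega_t-\sum_jg_jW^j_t$ satisfies
\begin{equation}\label{eq:bar}
\partial_t\bar\omega=\nu\Delta\omega+\tfrac12B(\omega,\omega)+f .
\end{equation}
Let $\Phi_t$ be the flow of $u$, and let $\Phi^*\sigma=(D\Phi)^{-1}\sigma\circ\Phi$ denote the pullback of a vector field. We write $\cH_L$ for the Cameron--Martin space on $[0,L]$ and $\slt$ for the real traceless $2\times2$ matrices.

The set $\sF$ is compact under locally uniform convergence. We make the shifted force part of the state and consider three Markov chains indexed by $n\in\N$. The \emph{base process} is $(f_{n+\cdot},\omega_n)\in\sF\times L^2$. The \emph{one-point process} also records $x_n=\Phi_n(x)$. The \emph{projective process} records in addition the line spanned by $D\Phi_n(x)v$. Stationarity and ergodicity always refer to discrete time.

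\subsection{\textit{A priori} estimates}

The following bounds are standard (compare \cite[Chapter 2]{KS} and \cite[Section 2.2]{CR}). We recall their proofs in Appendix~\ref{a:bounds}. Let
\[
\cE_T:=1+\sup_{t\le T}\big(\|\omega_t\|^2+|W_t|^2\big)+\int_0^T\|\omega_t\|_{H^1}^2\,\dif t .
\]

\begin{proposition}\label{prop:bounds}
There are $\eta_0,\alpha>0$ such that the following hold.
\begin{enumerate}
\item[(a)] $\E\|\omega_t\|^2\le e^{-\nu t}\|\omega_0\|^2+C$, and $\E e^{\eta\|\omega_t\|^2}\le C\exp(\eta e^{-\nu t}\|\omega_0\|^2)$ for $0<\eta\le\eta_0$. If $\eta$ is small in terms of $T$, then $\E e^{\eta\cE_T}\le C(T)e^{C\eta\|\omega_0\|^2}$.
\item[(b)] For $0<t\le T$, the function $\omega_t$ is real-analytic and $\|\omega_t\|_{H^r}\le C(r,T)t^{-r/2}\cE_T^{C(r)}$ for $r\in\N$. Also $\int_0^T\|\nabla u_t\|_{C^\alpha}^{4/3}\,\dif t\le C(T)\cE_T$.
\item[(c)] Fix $W$. If $\omega_0^n\to\omega_0$ weakly in $L^2$ and $f^n\to f$, then $\omega^n_t\to\omega_t$ in $L^2$ for each $t>0$, and $u^n\to u$ in $L^1([0,T];C^1)$.
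\end{enumerate}
\end{proposition}

Put $I_t:=\int_0^t\|\nabla u_r\|_{L^\infty}\,\dif r$. By (a) and (b), for all $K,\eta,T>0$,
\begin{equation}\label{eq:lip}
\E e^{KI_T}\le C(K,\eta,T)e^{\eta\|\omega_0\|^2},\qquad \E I_1\le C(1+\|\omega_0\|^2)^{3/4}.
\end{equation}
Under any stationary measure, $\omega_0$ is smooth and $\sup_{t\le1}\|\omega_t\|_{H^r}$ has all moments, for every $r$. The $L^2$ and $H^1$ energy estimates for the adjoint of \eqref{eq:scalar}, with interpolation, give for $\delta\in[0,1]$
\begin{equation}\label{eq:U}
\|\cU_t\|_{H^{-\delta}\to H^{-\delta}}\le e^{\delta I_t},\qquad \|\cU_1\|_{H^{-\delta}\to L^2}\le\kappa^{-\delta/2}e^{\delta I_1}.
\end{equation}

\subsection{Moving the Jacobian without moving the fluid}

For $\chi\in\cH_1$, let $\omega^\chi_t$ be the derivative of $\omega_t$ with respect to $W$ in the direction $\chi$, and let
\[
Z_\chi:=\int_0^1\Phi_t^*\sigma_{\omega_t^\chi}\,\dif t .
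\]
Thus replacing $W$ by $W+s\chi$ replaces $\Phi_1$ by $\Phi_1\circ(\id+sZ_\chi+o(s))$. The next result is proved in Section~\ref{s:nondeg}.

\begin{proposition}[Relative nondegeneracy]\label{prop:nondeg}
Under Assumption~\ref{asmp}, almost every path $W$ has the following property. For every $f\in\sF$, every smooth $\omega_0$ and every $x\in\T^2$, the closure of
\[
\big\{(\omega_1^\chi,Z_\chi(x),DZ_\chi(x)):\chi\in\cH_1\big\}\subseteq H^5\times\R^2\times\slt
\]
contains $\{0\}\times\{0\}\times\slt$.
\end{proposition}

\subsection{Holonomies}

\begin{definition}
Fix an initial state $z$ of the base process. Two noise paths $W,W'$ are \emph{asymptotic with holonomy $H$} if $\|\omega_n'-\omega_n\|\to0$ and $\Phi_n^{-1}\circ\Phi_n'\to H$ in $C^1$. If $z=(f,\omega_0,x)$ is a state of the one-point process, we also require $D\Phi_n(x)^{-1}D\Phi_n'(x)\to DH(x)$.
\end{definition}

A holonomy is an area-preserving $C^1$ diffeomorphism. The following result, proved in Section~\ref{s:holonomy}, does not use Assumption~\ref{asmp}.

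\begin{proposition}[Existence of holonomies]\label{prop:holonomy}
Let $\mu$ be an ergodic stationary measure of the base or the one-point process, and let $\cG$ be a set of pairs $(z,W)$ of full $\mu\otimes\P$ measure. For each $(z,W)$ in a set of positive measure there is $C(z,W)<\infty$ with the following property. For each $\chi$ in a dense subset of $\cH_1$, there is a divergence-free $C^1$ vector field $Z$ such that:
\begin{enumerate}
\item[(i)] $\|Z-Z_\chi\|_{C^1}\le C(z,W)\big(\|\omega_1^\chi\|_{H^5}+|Z_\chi(x)|\big)$, where the last term is omitted for the base process;
\item[(ii)] for all sufficiently small rational $s$ there is a path $W^s$, with $(z,W^s)\in\cG$, such that $W,W^s$ are asymptotic with holonomy $H_s=\id+sZ+o(s)$ in $C^1$.
\end{enumerate}
\end{proposition}

In Sections~\ref{s:lyap} and~\ref{s:mixing} we deduce Theorem~\ref{thm:main} from these two propositions.

\section{Positivity of the Lyapunov exponents}\label{s:lyap}

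We use Ledrappier's form of Furstenberg's criterion. The idea of applying it to the time-reversed chain is taken from \cite[Proposition 3.1]{CR}.

\begin{theorem}[\cite{Led}]\label{thm:led}
Let $T$ be a measure-preserving map of a standard probability space $(X,\rho)$, and let $A\colon X\to\SL(2,\R)$ have $\log\|A\|\in L^1$ and zero top Lyapunov exponent. If the probability measure $\pi_x(\dif v)\rho(\dif x)$ on $X\times\R P^1$ is invariant under $(x,v)\mapsto(Tx,A(x)v)$, then $A(x)_*\pi_x=\pi_{Tx}$ almost surely.
\end{theorem}

\begin{proposition}\label{prop:lyap}
Every stationary measure of the projective process gives a positive mean $\lambda$ to the function $\psi(f,\omega_0,x,v):=\E\log|D\Phi_1(x)v|$, where $|v|=1$.
\end{proposition}

\begin{proof}
Otherwise some ergodic stationary measure has $\lambda\le0$. Let $\mu$ be its one-point marginal, $(z_n)$ the stationary one-point process, $A_n:=D\Phi_n(x)$, and $\lambda^+\ge0$ the top Lyapunov exponent of $A_n$.

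\textbf{Step 1 (a measure determined by the future).} Let $\fm_n$ be the image under $A_n^{-1}$ of the uniform measure on $\R P^1$. The Ces\`aro means of $\fm_n$ are bounded in $L^2(\mu\otimes\P;H^{-1}(\R P^1))$. By Mazur's lemma, there are deterministic convex combinations $\sum_nc_{k,n}\fm_n$ of Ces\`aro means of length at least $k$ that converge almost surely, as $k\to\infty$, to a probability measure $\fm(z_0,W)$. Ces\`aro means are asymptotically shift invariant, so
\begin{equation}\label{eq:equiv}
\fm(z_0,W)=(A_n^{-1})_*\fm(z_n,W_{n+\cdot}-W_n)\quad\text{almost surely}.
\end{equation}

\textbf{Step 2 ($\fm$ depends only on $z_0$).} Let $\pi_z:=\E\,\fm(z,W)$. Suppose $\lambda^+>0$. Then $\fm$ is the Dirac mass at the stable Oseledets direction. By the ergodic theorem $n^{-1}\log|A_nv|\to\lambda\le0$, so this direction is $v$ almost surely. Since $W$ is independent of $(z_0,v)$, we get $\fm=\pi_{z_0}$.

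Suppose $\lambda^+=0$. Let $X$ be the space of stationary histories of states and noise increments up to time $0$, and let $T$ delete the last step. Let $A$ be the inverse of the Jacobian of that step. By \eqref{eq:equiv}, $\pi_{z_0}=\E[(A_1^{-1})_*\pi_{z_1}\mid z_0]$, which by the Markov property is the invariance required in Theorem~\ref{thm:led}. Hence $(A_n^{-1})_*\pi_{z_n}=\pi_{z_0}$ almost surely. The left side is $\E[\fm\mid z_0,W|_{[0,n]}]$, so again $\fm=\pi_{z_0}$.

\textbf{Step 3 (contradiction).} Let $\cG$ be the set of $(z,W)$ for which $\sum_nc_{k,n}\fm_n\to\pi_z$. Choose $(z,W)\in\cG$ satisfying Propositions~\ref{prop:nondeg} and~\ref{prop:holonomy}. Along $W^s$ the Jacobians satisfy $A_n^{-1}A_n^s\to DH_s(x)$. Since $c_{k,n}\to0$ for each $n$, it follows that $\pi_z=(DH_s(x)^{-1})_*\pi_z$. So $DZ(x)$ lies in the Lie algebra of the stabilizer of $\pi_z$. By (i) and Proposition~\ref{prop:nondeg}, the matrices $DZ(x)$ are dense in $\slt$. But $\SL(2,\R)$ preserves no probability measure on $\R P^1$.
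\end{proof}

\begin{corollary}[Uniform expansion]\label{cor:expansion}
There are $\lambda_0,C_*>0$ such that for all $f,\omega_0,x$, all unit vectors $v$ and all $n\in\N$,
\[
\E\log|D\Phi_n(x)v|\ge\lambda_0n-C_*(1+\|\omega_0\|^2).
\]
\end{corollary}

\begin{proof}
If not, then for each $k$ the inequality fails with $\lambda_0=1/k$ and $C_*=k$, at a time $n_k$ and for data with vorticity $\omega_0^k$. By \eqref{eq:lip} and Proposition~\ref{prop:bounds}(a), the left side is at least $-C(n+\|\omega_0\|^2)$. Hence $n_k/(1+\|\omega_0^k\|^2)\to\infty$. Average the laws of the projective process over the times $1,\dots,n_k-1$. These averages give $\|\omega\|^2$ a bounded mean, and they are tight by Proposition~\ref{prop:bounds}(b). The process is Feller by Proposition~\ref{prop:bounds}(c), so any limit point is stationary. The function $\psi$ is continuous, and uniformly integrable by \eqref{eq:lip}. So it has nonpositive mean under the limit, contradicting Proposition~\ref{prop:lyap}.
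\end{proof}

\section{Exponential mixing}\label{s:mixing}

\subsection{Mixing without a rate}

\begin{proposition}\label{prop:qual}
For all $R,\delta>0$, we have $n^{-1}\sum_{k=1}^n\E\|\varphi_k\|_{H^{-\delta}}^2\to0$, uniformly over $\kappa\in[0,1]$, $f\in\sF$, $\|\omega_0\|\le R$ and $\|\varphi_0\|\le1$.
\end{proposition}

\begin{proof}
\textbf{Step 1 (an equivariant covariance).} The unit ball of $L^2$ is compact in $H^{-\delta}$. With $\varphi$ in this ball, the chain $(\kappa,f_{n+\cdot},\omega_n,\varphi_n)$ is Feller, by Proposition~\ref{prop:bounds}(c) and uniqueness of weak solutions of \eqref{eq:scalar}. If the claim fails, averaging as above gives a stationary measure under which $\varphi$ is not almost surely zero. We may take it ergodic. Then $\kappa$ is constant, and $\kappa=0$ because $\|\varphi_1\|\le e^{-\kappa}\|\varphi_0\|$. Let $\mu$ be the base marginal and
\[
\Sigma(z):=\E[\varphi_0\otimes\varphi_0\mid z_0=z]\in L^2(\T^2\times\T^2).
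\]
By stationarity, $\Sigma(z_1)$ is the conditional expectation given $z_1$ of $\Sigma(z_0)\circ(\Phi_1^{-1}\times\Phi_1^{-1})$. These two random variables have the same second moment, so they are equal. Therefore
\begin{equation}\label{eq:Sigma}
\Sigma(z_n)=\Sigma(z_0)\circ(\Phi_n^{-1}\times\Phi_n^{-1})\quad\text{for all }n
\end{equation}
almost surely, and $\Sigma\ne0$ almost surely by ergodicity.

\textbf{Step 2 (holonomies preserve it).} By Lusin's theorem, $\Sigma$ is continuous on a compact set of measure greater than $1/2$. Let $\cG$ consist of the $(z,W)$ for which $\Sigma(z)\neq0$, \eqref{eq:Sigma} holds, and $z_n$ visits this set with frequency greater than $1/2$. Choose $(z,W)\in\cG$ satisfying Propositions~\ref{prop:nondeg} and~\ref{prop:holonomy}. The trajectories driven by $W$ and $W^s$ visit the compact set simultaneously infinitely often. Along these times $\Sigma(z_n^s)-\Sigma(z_n)\to0$. By \eqref{eq:Sigma}, $\Sigma(z)$ is invariant under $H_s\times H_s$.

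View $\Sigma(z)$ as a nonzero compact symmetric operator on mean-zero functions. Let $\phi=(\phi_1,\dots,\phi_d)$ be an orthonormal basis of the eigenspace of a nonzero eigenvalue. Then $\phi\circ H_s=O_s\phi$ with $O_s$ orthogonal. Differentiating at $s=0$ in the sense of distributions gives
\begin{equation}\label{eq:Z}
Z\cdot\nabla\phi=M_Z\phi,\qquad M_Z\text{ a constant skew-symmetric matrix}.
\end{equation}

\textbf{Step 3 (contradiction).} Let $\mathfrak h$ be the vector space of divergence-free $C^1$ fields satisfying \eqref{eq:Z}. For each $x$, the pairs $(Z(x),DZ(x))$ with $Z\in\mathfrak h$ form a linear subspace of $\R^2\times\slt$. It is closed, so it contains $\{0\}\times\slt$ by (i) and Proposition~\ref{prop:nondeg}. If $Z(x)=0$, then $Z(x+y)=DZ(x)y+o(|y|)$. Hence $\mathfrak h$ spans $\R^2$ at each point of a punctured neighborhood of $x$. As $x$ is arbitrary, $\mathfrak h$ spans $\R^2$ outside a finite set.

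Outside this set, \eqref{eq:Z} locally expresses $\nabla\phi$ as a linear function of $\phi$ with $C^1$ coefficients, so $\phi$ is $C^1$ there. At such a point $x$, take $Z\in\mathfrak h$ with $Z(x)=0$ and $DZ(x)=\operatorname{diag}(1,-1)$. Expanding \eqref{eq:Z} to first order gives $M_Z\partial_1\phi(x)=\partial_1\phi(x)$ and $M_Z\partial_2\phi(x)=-\partial_2\phi(x)$. As $M_Z$ is skew, $\nabla\phi(x)=0$. Thus $\phi$ is constant, and having mean zero it vanishes. This is a contradiction.
\end{proof}

\subsection{Contraction at high frequencies}

\begin{lemma}\label{lem:moment}
There are $T\in\N$, $\delta,\theta_0\in(0,1)$, $0<\eta\le\eta_0/4$ and $R>0$, with $e^{-\nu T}\le1/2$, such that $V(\omega):=e^{\eta\|\omega\|^2}$ satisfies, for all $f$, $x$ and $|v|=1$,
\begin{align*}
\E\big[V(\omega_T)|D\Phi_T(x)v|^{-2\delta}\big]&\le\theta_0V(\omega_0)&&\text{if }\|\omega_0\|\le R,\\
\E\big[V(\omega_T)e^{2\delta I_T}\big]&\le\theta_0V(\omega_0)&&\text{if }\|\omega_0\|\ge R.
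\end{align*}
\end{lemma}

\begin{proof}
Put $K=4C_*$ and $Y:=K(\|\omega_0\|^2-\|\omega_T\|^2)$. We will take $\eta=K\delta$. By Corollary~\ref{cor:expansion} and Proposition~\ref{prop:bounds}(a), we can fix $T$ so large that $X:=Y+2\log|D\Phi_T(x)v|$ has $\E X\ge1$ for all data. Fix a small $\delta_0>0$. By Cauchy--Schwarz and \eqref{eq:lip},
\[
\E e^{\delta_0(2I_T-Y)}\le Ce^{-\delta_0K\|\omega_0\|^2/4},
\]
which is at most $1/2$ for $\|\omega_0\|\ge R$, if $R$ is large. Jensen's inequality gives the second bound, with constant $2^{-\delta/\delta_0}$, for every $\delta\le\delta_0$. For $\|\omega_0\|\le R$, the moment $\E e^{\delta_0|X|}$ is bounded. Hence $\E e^{-\delta X}\le1-\delta+C\delta^2$, which is less than $1$ for small $\delta$.
\end{proof}

Let $\Pi_{\le N}$ and $\Pi_{>N}$ be the Fourier projections to $|k|\le N$ and $|k|>N$.

\begin{proposition}\label{prop:high}
Fix $\theta_1\in(\theta_0,1)$. There is $N$ such that, for all $\kappa,f,\omega_0$ and all $\varphi$ with $\Pi_{\le N}\varphi=0$,
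\[
\E\big[V(\omega_T)\|\cU_T\varphi\|_{H^{-\delta}}^2\big]\le\theta_1V(\omega_0)\|\varphi\|^2_{H^{-\delta}}.
\]
\end{proposition}

\begin{proof}
For $\|\omega_0\|\ge R$ this follows from \eqref{eq:U} and Lemma~\ref{lem:moment}. So if the claim fails, there are counterexamples $(\kappa_n,f^n,\omega_0^n,\varphi^n)$ with $N=N_n\to\infty$, $\|\omega_0^n\|\le R$ and $\|\varphi^n\|_{H^{-\delta}}=1$. We may assume that $\kappa_n\to\kappa$, $f^n\to f$ and $\omega_0^n\to\omega_0$ weakly. Then $V(\omega_0)\le\liminf V(\omega_0^n)$ and $V(\omega_T^n)\to V(\omega_T)$. The random variables under the expectation have bounded second moments. If $\kappa>0$, they tend to zero by the second bound in \eqref{eq:U}, since $\|\varphi^n\|_{H^{-1}}\to0$. So $\kappa=0$.

The functions $w_n=|\nabla|^{-\delta}\varphi^n$ have norm one and tend weakly to zero. Along a subsequence they have a microlocal defect measure \cite{Ger}. This is a probability measure $\rho$ on $\T^2\times S^1$ such that $\langle Pw_n,w_n\rangle\to\int p\,\dif\rho$ for each classical pseudodifferential operator $P$ of order zero with principal symbol $p$. For a smooth area-preserving diffeomorphism $\Phi$, the change of variables formula for symbols and the identity $|D\Phi^{-\top}\xi|=|D\Phi\,\xi^\perp|$ give
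\begin{equation}\label{eq:defect}
\lim_n\|\varphi^n\circ\Phi^{-1}\|_{H^{-\delta}}^2=\int|D\Phi(x)\xi^\perp|^{-2\delta}\,\rho(\dif x,\dif\xi).
\end{equation}
By duality and interpolation, $\|\varphi\circ\Psi^{-1}\|_{H^{-\delta}}\le\|D\Psi\|_{L^\infty}^\delta\|\varphi\|_{H^{-\delta}}$ for area-preserving $\Psi$. Mollifying $u$ therefore extends \eqref{eq:defect} to $\Phi=\Phi_T$. For the same reason, on the left we may replace $\Phi_T$ by any area-preserving maps that converge to it in $C^1$.

Now $\cU^n_T\varphi^n$ is the average of $\varphi^n\circ(\Phi^n_T)^{-1}$ over an independent planar Brownian motion $\tilde W$, where $\Phi^n$ is the flow of $\dif x=u^n_t(x)\,\dif t+\sqrt{2\kappa_n}\,\dif\tilde W_t$. By Proposition~\ref{prop:bounds}(c), $\Phi_T^n\to\Phi_T$ in $C^1$ for each $(W,\tilde W)$. Since $\rho$ is deterministic, Jensen's inequality, uniform integrability and Lemma~\ref{lem:moment} give
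\[
\limsup_n\E\big[V(\omega^n_T)\|\cU^n_T\varphi^n\|_{H^{-\delta}}^2\big]\le\int\E\big[V(\omega_T)|D\Phi_T(x)\xi^\perp|^{-2\delta}\big]\,\dif\rho\le\theta_0V(\omega_0).
\]
This is a contradiction.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b_n$ be the supremum, over $\kappa,f,\omega_0$ and $\|\varphi\|_{L^2}\le1$, of
\[
\frac1{nV(\omega_0)}\sum_{k=1}^n\E\big[V(\omega_{kT})\|\cU_{kT}\varphi\|^2_{H^{-\delta}}\big].
\]
Each expectation is at most $CV(\omega_0)^{1/2}$, so this quantity is small when $\|\omega_0\|$ is large. For bounded $\omega_0$ it tends to zero, by Cauchy--Schwarz and Proposition~\ref{prop:qual}. Thus $b_n\to0$.

Let $\|\varphi_0\|_{H^{-\delta}}=1$ and $a_k:=\E[V(\omega_{kT})\|\varphi_{kT}\|^2_{H^{-\delta}}]/V(\omega_0)$. Write $\cU_{r,t}$ for the solution operator from time $r$ to time $t$. Define $\psi_0=\varphi_0$ and $\psi_{j+1}=\cU_{jT,(j+1)T}\Pi_{>N}\psi_j$. Then, using Proposition~\ref{prop:high},
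\[
\varphi_{kT}=\psi_k+\sum_{j<k}\cU_{jT,kT}\Pi_{\le N}\psi_j,\qquad \E\big[V(\omega_{jT})\|\psi_j\|^2_{H^{-\delta}}\big]\le\theta_1^jV(\omega_0).
\]
Also $\|\Pi_{\le N}\psi_j\|\le N^\delta\|\psi_j\|_{H^{-\delta}}$. The Markov property and Minkowski's inequality now give
\[
a_k\le C,\qquad \frac1n\sum_{k=1}^na_k\le C(n^{-1}+b_n).
\]
The first bound, applied from time $kT$, shows that $a_n\le Ca_k$ for $k\le n$. So the second shows that $a_n\to0$, uniformly in all the data. Fix $T_*=nT$ with $a_n\le1/2$. Iterating,
\begin{equation}\label{eq:iter}
\E\big[V(\omega_{jT_*})\|\varphi_{jT_*}\|^2_{H^{-\delta}}\big]\le2^{-j}V(\omega_0)\|\varphi_0\|^2_{H^{-\delta}}.
\end{equation}
By \eqref{eq:lip} and \eqref{eq:U}, the left side controls $\E\sup\|\varphi_t\|^2_{H^{-\delta}}$ over $t\in[jT_*,(j+1)T_*]$. Summing in $j$ proves \eqref{eq:main1} whenever $e^{\gamma T_*}<2$.

At the time $t_0=2\nu^{-1}\log(2+\|\omega_0\|)$ we have $\E V(\omega_{t_0})\le C$. Use $\|\varphi_t\|\le\|\varphi_0\|$ up to time $t_0$ and \eqref{eq:main1} afterwards. This shows that $Y:=\sup_te^{\gamma t}\|\varphi_t\|_{H^{-1}}^2/\|\varphi_0\|^2$ has $\E Y\le C(2+\|\omega_0\|)^q$ for some $q\ge1$. Put $\eps=\min(1/2,1/(pq))$. Since $\|\varphi_t\|_{H^{-1}}\le\|\varphi_0\|$, we have $\|\varphi_t\|_{H^{-1}}\le(Ye^{-\gamma t})^\eps\|\varphi_0\|$. This gives \eqref{eq:main2}, with $K$ a constant multiple of $Y^\eps(2+\|\omega_0\|)^{-q\eps}$.
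\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ed}]
As in \cite[Proposition 2.12]{CR}, interpolation gives
\[
\|\cU_t\|^4_{H^1\to H^{-1}}\le\|\cU_t\|^2_{H^2\to H^{-1}}\le C\sum_k|k|^{-4}\|\cU_te_k\|^2_{H^{-1}},
\]
and we apply \eqref{eq:main1} to each term. For the second claim, use \eqref{eq:iter} at the last time $jT_*\le t-1$, and then the second bound in \eqref{eq:U} together with \eqref{eq:lip}.
\end{proof}

\section{Coupling along the reachable directions}\label{s:holonomy}

We prove Proposition~\ref{prop:holonomy} for the one-point process. For the base process, delete $x$ throughout and do not recenter. We work on the space $\Omega$ of two-sided stationary sequences of states and noise increments. The unit time shift $\theta$ is invertible and ergodic. A sequence $M_n\geq1$ is called \emph{tempered} if $\log M_n=o(n)$. This holds almost surely for a stationary sequence with integrable logarithm.

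\subsection{Analytic coordinates and a linear feedback}

We describe the state by $y_t:=(\omega_t(x_t+\cdot),x_t)$. Differences of nearby states lie in $\X:=H^5\times\R^2$, whose norm we denote by $|\cdot|$. Recentering at the tracer makes the dynamics analytic in $x$.

\begin{lemma}\label{lem:holo}
For each $L\in\N$ there is a random variable $M\ge1$ with $\E\log M<\infty$ and the following property. For $t\in[0,L]$, the change in $y_t$ caused by replacing $(y_0,W)$ with $(y_0+d,W+\chi)$ extends holomorphically to the ball of radius $1/M$ in the complexification of $\X\times\cH_L$, and is bounded there by $1$. For $t>0$ its derivative in $d$ is compact.
\end{lemma}

\begin{proof}
Put $h_t=\bar\omega_t(x_t+\cdot)$ and $\tilde\omega_t=h_t+\sum_jg_j(x_t+\cdot)W^j_t$. By \eqref{eq:bar},
\[
\partial_th=\nu\Delta\tilde\omega+\tfrac12B(\tilde\omega,\tilde\omega)+\sigma_{\tilde\omega}(0)\cdot\nabla h+f_t(x+\cdot),\qquad \dot x=\sigma_{\tilde\omega}(0).
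\]
Apart from the term $\nu\Delta h$, the right sides define an entire map of $(h,x,W_t)\in H^5\times\mathbb C^2\times\mathbb C^m$ into $H^4\times\mathbb C^2$. Within distance one of the real trajectory, its Lipschitz constant is at most $Q=C\sup_{t\le L}(1+\|\omega_t\|_{H^5}+|W_t|)^2$. We have $\|e^{\nu t\Delta}\|_{H^4\to H^5}\le Ct^{-1/2}$. So Picard iteration for the difference of the two solutions converges in the norm $\sup_te^{-CQ^2t}|\cdot|$, and gives the first claim with $M=e^{C(L)Q^2}$. By Duhamel's formula, the derivative maps into $H^{11/2}\times\R^2$.
\end{proof}

We need the multiplicative ergodic theorem in the following form (see \cite{Rue,GTQ}, and \cite[Section 5]{DZZ} for the tempered bounds).

\begin{theorem}\label{thm:met}
Let $(\cC_n)_{n\in\Z}$ be a stationary ergodic sequence of compact operators on a separable Hilbert space, with $\E\log^+\|\cC_0\|<\infty$. For all but countably many $\gamma$ there are $\alpha>0$ and, almost surely, a tempered sequence $M_k$ and finite-rank projections $P_k$ with the following properties. We have $\cC_kP_k=P_{k+1}\cC_k$, the map $\cC_k\colon\ran P_k\to\ran P_{k+1}$ is bijective, and the evolution $\cC_{k,n}$ from time $k\geq0$ to time $n\geq0$ satisfies
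\[
\|\cC_{k,n}(1-P_k)\|\le M_ke^{-(\gamma+\alpha)(n-k)}\quad(n\ge k),\qquad \|\cC_{k,n}P_k\|\le M_ke^{(\gamma-\alpha)(k-n)}\quad(n\le k).
\]
\end{theorem}

For integers $r\le t$, let $J_{r,t}$ be the derivative of $y_t$ with respect to $y_r$. Let $R_t^\ell\subseteq\X$ be the closure of the range of the derivative of $y_t$ with respect to the noise increments on $[t-\ell,t]$. The \emph{reachable space} $R_t$ is the closure of $\bigcup_\ell R_t^\ell$. Note that $J_{r,t}R_r\subseteq R_t$. Set $\Lambda:=\E\log(2+\|J_{0,1}\|)$.

Given $L\in\N$, we divide time into blocks $[t_n,t_{n+1}]$, where $t_n=1+nL$. Let $\xi_n$ be the noise increment on block $n$. Let $J_n$ and $A_n$ be the derivatives of $y_{t_{n+1}}$ with respect to $y_{t_n}$ and $\xi_n$. If $E\subseteq\cH_L$ is a finite-dimensional space of smooth paths, let $\xi_n^E$ be the orthogonal projection of $\xi_n$ to $E$. It is a standard Gaussian vector independent of $\xi_n-\xi_n^E$.

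\begin{lemma}\label{lem:feedback}
For each $\Gamma>0$ there are $L$, $E$, $\eps>0$ and a bounded Lipschitz function $K(f,y,e)$, with values in the linear maps $\X\to E$ and vanishing for large $|e|$, such that the following holds. Set $K_n:=K(f_{t_n+\cdot},y_{t_n},\xi_n^E)$ and
\[
\cC_n:=J_n+A_nK_n,\qquad X_n:=\log\big(e^{-\Gamma L}+\|\cC_n|_{R_{t_n}}\|+\eps\|A_n\|\big).
\]
Then $\E\log(1+\|\cC_n\|)<\Lambda L$ and $\E X_n<-(\Gamma-1)L$.
\end{lemma}

\begin{proof}
With suprema over the unit ball of $R_0$, define
\[
p_n:=\sup_d\dist(J_{0,n}d,J_{0,n}R_0^n),\qquad q_n:=\sup_d\dist(J_{0,n}d,R_n^n).
\]
Apply Theorem~\ref{thm:met} to $J_{k,k+1}$. As $P_0$ has finite rank, $P_0R_0=P_0R_0^\ell$ for some $\ell$. So each $d$ in the unit ball of $R_0$ differs from an element of $R_0^\ell$ by an element of $\ker P_0$ of bounded norm. Hence $p_n=O(e^{-\gamma n})$ almost surely, for every $\gamma$. Also $q_{2n}\le(p_n\circ\theta^n)\|J_{0,n}\|$. It follows that $L^{-1}\log q_L\to-\infty$ in probability along even $L$. Since $q_L\le\|J_{0,L}\|$ and $L^{-1}\log^+\|J_{0,L}\|$ is uniformly integrable, we can fix $L$ with $\E\log(e^{-\Gamma L}+q_L)<-(\Gamma-1)L$.

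We start from the regularized control of \cite{HM06}, namely $K^\beta:=-A_n^*(A_nA_n^*+\beta)^{-1}J_n$. The operator $J_n+A_nK^\beta=\beta(A_nA_n^*+\beta)^{-1}J_n$ has norm at most $\|J_n\|$. Since $J_n$ is compact, it converges in norm, as $\beta\to0$, to the projection of $J_n$ onto $(\ran A_n)^\perp$. The restriction of this limit to $R_{t_n}$ has norm $q_L\circ\theta^{t_n}$. So for small $\beta$, both inequalities hold for $K^\beta$ and $\eps=0$.

By dominated convergence, these strict inequalities survive the following approximations. First project the compact operator $K^\beta$ onto a finite-dimensional space of smooth paths, and truncate it to be bounded. Then approximate it in probability by uniformly bounded Lipschitz functions of the stated form, enlarging $E$ as needed. Finally take $\eps$ small.
\end{proof}

\subsection{The perturbed noise}

By Gr\"onwall's inequality and the ergodic theorem, there is a deterministic $\Gamma_0\ge1$ such that almost surely, with a random constant $C$, for all $t\ge0$ and all vector fields $w$,
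\begin{equation}\label{eq:flowgrowth}
\|\Phi_t^*w\|_{C^2}\le Ce^{\Gamma_0t}\|w\|_{C^2},\qquad\|D\Phi_t\|^3_{C^1}\le Ce^{\Gamma_0t}.
\end{equation}
The two-constants theorem gives an absolute $\vartheta>0$ with the following property. If a holomorphic function is bounded by $1$ on the unit disc, and by $\epsilon$ on a subset of $[-\frac12,\frac12]$ of measure $\frac12$, then it is bounded by $C\epsilon^\vartheta$ on $\{|s|\le\frac12\}$. Fix $\Gamma$ with
\begin{equation}\label{eq:Gamma}
\vartheta(\Gamma-2)>2\Lambda+\Gamma_0+2,
\end{equation}
and apply Lemma~\ref{lem:feedback}.

The map $\theta^L$ has finitely many ergodic components. Apply Markov's inequality to the means over these components of the nonnegative variables $\log(1+\|\cC_0\|)$ and $X_0+\Gamma L$. This gives a component $\Omega'$ on which, almost surely for all large $n$,
\begin{equation}\label{eq:birk}
\sum_{k<n}\log(1+\|\cC_k\|)\le2\Lambda Ln,\qquad\sum_{k<n}X_k\le-(\Gamma-2+c_0)Ln,
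\end{equation}
for some $c_0>0$. Being invariant, $\Omega'$ agrees up to a null set with an event determined by the trajectory up to time $0$, and we take this version.

Fix $\chi\in\cH_1$. For real $s$, define a perturbed trajectory as follows. Leave everything up to time $0$ unchanged, put $W^s=W+s\chi$ on $[0,1]$, and recursively set
\[
d_n(s):=y^s_{t_n}-y_{t_n},\qquad\xi_n^s:=\xi_n+K_nd_n(s).
\]
Here $K_n$ is evaluated on the \emph{unperturbed} trajectory. Denote this transformation of $\Omega$ by $S_s$. For $n\le\infty$, let $D_n(s)$ be the event that $|d_k(s)|\le\eps_0e^{-k}$ for all $0\le k<n$, where $\eps_0\le1$ is small in terms of $K$ and $\eps$. Finite-dimensional transformations of the noise of this kind are used in \cite{KNS}.

\begin{lemma}\label{lem:ac}
If $|s|\le1$, $n\le\infty$, and the event $\mathcal B$ is determined by the trajectory up to time $t_n$, then
$\P(D_n(s)\cap S_s^{-1}\mathcal B)\le C(\chi)\P(\mathcal B)^{1/2}$.
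\end{lemma}

\begin{proof}
Condition on the trajectory up to time $t_k$. This fixes $d_k$. If $|d_k|\le\eps_0$, the map $\xi_k\mapsto\xi_k^s$ changes only $\xi_k^E$, by a function that is supported in a fixed ball and has Lipschitz norm at most $C|d_k|\le1/2$. By the change of variables formula, the conditional law of $\xi_k^s$ is at most $1+C|d_k|$ times Wiener measure. For finite $n$, integrate out the blocks from the last to the first. This costs a factor of at most $\prod_k(1+C\eps_0e^{-k})\le C$, and leaves the probability of $\mathcal B$ when only the noise on $[0,1]$ is shifted. This inequality between measures extends to $n=\infty$ by the monotone class theorem. The Cameron--Martin formula and Cauchy--Schwarz finish the proof.
\end{proof}

\subsection{The perturbation stays on a stable manifold}

Fix $\gamma\in(\Gamma_0L,\Gamma_0L+1)$ for which Theorem~\ref{thm:met} applies to $(\cC_n)$ on $\Omega'$. The cocycle $\cC_n$ contracts the reachable spaces, but it may expand other directions. The next result shows that those directions are not excited.

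\begin{proposition}\label{prop:stable}
Almost surely on $\Omega'$, we have $|d_n(s)|\le Ce^{-\gamma n}|d_0(s)|$ for all sufficiently small $s$ and all $n\geq0$. The random constant $C$ does not depend on $\chi$.
\end{proposition}

\begin{proof}
\textbf{Step 1 (the stable manifold).} By Lemma~\ref{lem:holo} and Cauchy's estimates,
\begin{equation}\label{eq:rec}
d_{k+1}=\cC_kd_k+\mathcal N_k(d_k),
\end{equation}
where $\mathcal N_k$ is holomorphic for $|d|\le1/M_k$, with $\mathcal N_k(0)=0$ and $\|D\mathcal N_k(d)\|\le M_k|d|$. The sequence $M_k$ is tempered, and $\mathcal N_k$ does not depend on $\chi$. For small complex $w\in\ker P_0$, consider the Lyapunov--Perron equation
\[
\tilde d_n=\cC_{0,n}w+\sum_{0\le k<n}\cC_{k+1,n}(1-P_{k+1})\mathcal N_k(\tilde d_k)-\sum_{k\ge n}\cC_{k+1,n}P_{k+1}\mathcal N_k(\tilde d_k).
\]
By Theorem~\ref{thm:met}, the right side is a contraction on a small ball for the norm $\sup_ne^{\gamma n}|\tilde d_n|$. The fixed point is holomorphic in $w$ and solves \eqref{eq:rec}. It satisfies $|\tilde d_n|\le Ce^{-\gamma n}|w|$ and $\tilde d_0-w\in\ran P_0$. Take $w=(1-P_0)d_0(s)$. Then $d_0(s)-\tilde d_0(s)$ is holomorphic near $s=0$, vanishes at $0$, and takes values in $\ran P_0$. It suffices to prove that it vanishes identically.

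\textbf{Step 2 (consequences of a finite order of contact).} Suppose instead that $d_0-\tilde d_0=s^jb+O(s^{j+1})$, with $j\ge1$ and $0\ne b\in\ran P_0$. By \eqref{eq:rec}, $d_n-\tilde d_n=s^j\cC_{0,n}b+O(s^{j+1})$. We have $|\cC_{0,n}b|\ge M_n^{-1}e^{-(\gamma-\alpha)n}|b|$, while the $j$th Taylor coefficient of $\tilde d_n$ is $O(e^{-\gamma n})$. So the $j$th Taylor coefficient $d_{n,j}$ of $d_n$ satisfies
\begin{equation}\label{eq:lower}
|d_{n,j}|\ge e^{-\gamma n}\quad\text{for all large }n.
\end{equation}
Put $r_n:=c\,e^{-(2\Lambda L+1)n/j}$ with $0<c\le1$. We claim that if $c$ is small enough, then for all $n$,
\begin{equation}\label{eq:shadow}
d_k\text{ is holomorphic and }|d_k|\le\eps_0e^{-k}\text{ on }\{|s|<r_n\},\qquad 0\le k\le n.
\end{equation}
Indeed, as long as $|d_k|,|\tilde d_k|\le1/M_k$, the distance $|d_k-\tilde d_k|$ grows by a factor of at most $1+\|\cC_k\|$ per step. By \eqref{eq:birk}, it is at most $Ce^{2\Lambda Lk}r_n^j\le Cce^{-k}$ for $k\le n$. Also $|\tilde d_k|\le Cce^{-k}$. Since $M_k$ is tempered, the induction closes for small $c$.

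For $j\in\N$ and rational $c\in(0,1]$, let $\Omega_{j,c}\subseteq\Omega'$ be the event that \eqref{eq:lower} and \eqref{eq:shadow} hold. It remains to show that each $\Omega_{j,c}$ is null.

\textbf{Step 3 (most perturbed trajectories are typical).} For real $s$, a superscript $s$ denotes evaluation on the perturbed trajectory. Differentiating the definition of $d_{k+1}(s)$ gives
\[
d'_{k+1}(s)=(J_k^s+A_k^sK_k)\,d_k'(s)=\big(\cC_k^s+A_k^s(K_k-K_k^s)\big)d_k'(s).
\]
The vector $d_0'(s)$ is the derivative of $y_1^s$ in the direction $\chi$, so it lies in $R^s_{t_0}$. By induction, $d_k'(s)\in R^s_{t_k}$ for all $k$. On $D_n(s)$ we have $\|K_k-K_k^s\|\le\eps$ for $k<n$. Therefore
\[
|d_n'(s)|\le Y_n\circ S_s\ \text{ on }D_n(s),\qquad\text{where } Y_n:=|d_0'(0)|\exp\sum_{k<n}X_k .
\]
By \eqref{eq:birk}, the event $\mathcal B_n:=\Omega'\cap\{Y_n>e^{-(\Gamma-2)Ln}\}$ has probability tending to zero. The map $S_s$ preserves $\Omega'$, and $\Omega_{j,c}\subseteq D_n(s)$ for $|s|<r_n$. Lemma~\ref{lem:ac} thus gives
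\[
\sup_{-r_n<s<r_n}\P\big(\Omega_{j,c}\cap\{|d_n'(s)|>e^{-(\Gamma-2)Ln}\}\big)\to0 .
\]
By Fubini's theorem and Fatou's lemma, almost surely on $\Omega_{j,c}$ there are infinitely many $n$ for which $|d_n'|\le e^{-(\Gamma-2)Ln}$ on half of the interval $[-r_n/4,r_n/4]$. By \eqref{eq:shadow}, the function $s\mapsto\frac12r_nd_n'(\frac12r_ns)$ is bounded by $1$ on the unit disc. For these $n$, the two-constants theorem and Cauchy's estimates give
\[
|d_{n,j}|\le C(j)\,r_n^{-j}e^{-\vartheta(\Gamma-2)Ln}=C(j,c)\,e^{(2\Lambda L+1-\vartheta(\Gamma-2)L)n}.
\]
By \eqref{eq:Gamma}, this is $o(e^{-\gamma n})$, contradicting \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holonomy}]
Let $\chi$ range over a countable dense set, and let $s$ be rational. We argue almost surely on $\Omega'$. For small $s$, the event $D_\infty(s)$ occurs by Proposition~\ref{prop:stable}. Hence $(z,W^s)\in\cG$ by Lemma~\ref{lem:ac}. Undoing the recentering costs one derivative, so Lemma~\ref{lem:holo} gives a tempered sequence $M_n$ with
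\[
\|\omega_t^s-\omega_t\|_{H^4}+|x_t^s-x_t|\le M_ne^{-\gamma n}|d_0(s)|,\qquad t\in[t_n,t_{n+1}].
\]
The maps $\Psi_t:=\Phi_t^{-1}\circ\Phi_t^s$ form the flow of $w_t^s:=\Phi_t^*(u_t^s-u_t)$. By \eqref{eq:flowgrowth} and $\gamma>\Gamma_0L$, the norm $\|w_t^s\|_{C^2}$ is bounded for $t\geq1$ by $|d_0(s)|$ times an integrable function of $t$ that is independent of $s$ and $\chi$. It is $O(s)$ for $t\le1$. So $\Psi_t$ converges in $C^1$ to a map $H_s=\id+\int_0^\infty w_t^s\,\dif t+O(s^2)$. By dominated convergence, $H_s=\id+sZ+o(s)$ in $C^1$, where
\[
Z=Z_\chi+\int_1^\infty\partial_sw_t^s|_{s=0}\,\dif t,\qquad\|Z-Z_\chi\|_{C^1}\le C|d_0'(0)|.
\]
The derivative of $x_1$ in the direction $\chi$ is $D\Phi_1(x)Z_\chi(x)$, so this gives (i). Finally, $D\Phi_t^s(x)=D\Phi_t(\Psi_t(x))D\Psi_t(x)$, and
\[
|D\Phi_t(x)^{-1}D\Phi_t(\Psi_t(x))-\id|\le C\|D\Phi_t\|_{C^1}^3|x_t^s-x_t|\to0 .
\]
Thus $D\Phi_t(x)^{-1}D\Phi_t^s(x)\to DH_s(x)$.
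\end{proof}

\section{Relative nondegeneracy}\label{s:nondeg}

We prove Proposition~\ref{prop:nondeg}. Write $\cs_k:=\cos(k\cdot x)$, $\sigma_k:=\sigma_{\cs_k}$, $L_k:=B(\cs_k,\cdot)$ and $N_k:=k^\perp k^\top\in\slt$. The matrices $N_k$ span $\slt$, and any two with non-parallel wavevectors generate it. Direct computation gives
\begin{gather}
\sigma_k=|k|^{-2}\sin(k\cdot x)k^\perp,\qquad D\sigma_k=|k|^{-2}\cs_kN_k,\qquad L_k=-\sigma_k\cdot\nabla(1+|k|^2\Delta^{-1}),\label{eq:L}\\
B(\cs_k,\cs_j)=\tfrac12(k^\perp\cdot j)\big(|k|^{-2}-|j|^{-2}\big)(\cs_{k-j}-\cs_{k+j}).\label{eq:B}
\end{gather}
Let $a,b$ be the wavevectors in Assumption~\ref{asmp}. A translation removes both phases. So $G$ contains $\cs_a$ and $\cs_b$ in case (A), and a function $g=\alpha\cs_a+\beta\cs_b$ with $\alpha\beta\ne0$ in case (B).

\subsection{The adjoint equation and Lie brackets}

The only property of $W$ that we use is the following qualitative Norris lemma (compare \cite{MP,HM11}).

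\begin{lemma}\label{lem:rough}
Almost every $W$ has this property. If $p(t,w)$ is a polynomial in $w\in\R^m$ with coefficients that are $C^1$ on an interval, and $p(t,W_t)=0$ on that interval, then $p\equiv0$.
\end{lemma}

\begin{proof}
Almost surely, the dyadic quadratic covariation of $W^i$ and $W^j$ is $\delta_{ij}t$ for all $t$. The quadratic variation of $p(t,W_t)$ is then $\int|\nabla_wp(t,W_t)|^2\,\dif t$. So $\nabla_wp(t,W_t)=0$, and we induct on the degree.
\end{proof}

Fix such a $W$, and suppose that the proposition fails for some $f,\omega_0,x$. By the Hahn--Banach theorem, there are $\zeta_1\in H^{-5}$ and a functional $\ell(Z)=p\cdot Z(x)+P(DZ(x))$, with $0\ne P\in\slt^*$, such that $\langle\zeta_1,\omega_1^\chi\rangle+\ell(Z_\chi)=0$ for all $\chi$. For divergence-free $\sigma$ we can write
\[
\ell_t(\sigma):=\ell(\Phi_t^*\sigma)=p_t\cdot\sigma(x_t)+P_t(D\sigma(x_t)),\qquad P_t(N)=P\big(D\Phi_t(x)^{-1}ND\Phi_t(x)\big).
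\]
In particular $P_t\ne0$ for every $t$. Let $\zeta_t$ solve the backward equation
\begin{equation}\label{eq:adj}
-\frac{\dif}{\dif t}\langle\zeta_t,h\rangle=\langle\zeta_t,\nu\Delta h+B(\omega_t,h)\rangle+\ell_t(\sigma_h)\quad\text{for all smooth mean-zero }h,
\end{equation}
with final value $\zeta_1$. By duality, $\langle\zeta_1,\omega_1^\chi\rangle+\ell(Z_\chi)=\sum_j\int_0^1\langle\zeta_t,g_j\rangle\dot\chi^j_t\,\dif t$. Hence $\langle\zeta_t,g_j\rangle=0$ for all $t$ and $j$.

By a \emph{field} we mean a vector field $Y=(Y^E,Y^L)$ on $C^\infty(\T^2)\times\T^2$ of the following kind. The Eulerian part $Y^E(t,\omega)$ is a smooth mean-zero function, and the Lagrangian part $Y^L(t,\omega)$ is a smooth divergence-free vector field on $\T^2$. Both are continuous polynomials in $\omega$ and smooth in $t$. We use the bracket $[Y,Y']=DY'\,Y-DY\,Y'$, and identify a function $h$ with the constant field $(h,0)$. Let
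\[
X:=\partial_t+\big(\nu\Delta\omega+\tfrac12B(\omega,\omega)+f_t,\ \sigma_\omega\big).
\]
Let $\cI$ be the smallest space of fields that contains $G$ and is invariant under bracketing with $X$ and with $G$. It is an ideal in the Lie algebra generated by $X$ and $G$, so it is a Lie algebra. If $h,h'\in\cI$ are constant, then
\begin{equation}\label{eq:Yh}
[h,X]=(\nu\Delta h+B(h,\omega),\sigma_h)\in\cI,\qquad[h',[h,X]]=B(h,h')\in\cI .
\end{equation}

\begin{lemma}\label{lem:null}
For $Y\in\cI$ and $t\in(0,1)$, we have $\langle\zeta_t,Y^E(t,\omega_t)\rangle+\ell_t(Y^L(t,\omega_t))=0$.
\end{lemma}

\begin{proof}
This holds for $Y\in G$. Suppose it holds for $Y$. Replace $\omega_t$ by $\bar\omega_t+\sum_jg_jw^j$ in the arguments of $Y$. The result is a polynomial in $w$ with $C^1$ coefficients, so it vanishes identically by Lemma~\ref{lem:rough}. Its derivative in $w^j$ at $w=W_t$ is the identity for $[g_j,Y]$. Its derivative in $t$ at $w=W_t$ is the identity for $[X,Y]$, by \eqref{eq:bar}, \eqref{eq:adj} and $\frac{\dif}{\dif t}\ell_t(\sigma)=\ell_t([u_t,\sigma])$.
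\end{proof}

\begin{lemma}\label{lem:one}
Assume (A). If $a\cdot x_t$ or $b\cdot x_t$ is constant on an interval, then on that interval $x_t$ is a fixed common zero of $\sigma_a$ and $\sigma_b$. If $N\in\slt$ and $P_t(N)=0$ on an interval, then $N=0$.
\end{lemma}

\begin{proof}
If $a\cdot u_t(x_t)=0$ on an interval, then $a\cdot\sigma_b(x_t)=0$ by Lemma~\ref{lem:rough}. So $\sin(b\cdot x_t)=0$ and $b\cdot x_t$ is constant. By symmetry $\sin(a\cdot x_t)=0$ too. This proves the first claim, and shows that neither $\cs_a(x_t)$ nor $\cs_b(x_t)$ vanishes on an interval.

Differentiating $P_t(N)=0$ gives $P_t([N,Du_t(x_t)])=0$. By Lemma~\ref{lem:rough}, $\cs_k(x_t)P_t([N,N_k])=0$ for $k=a,b$. So the matrices annihilated by $P_t$ throughout the interval form an ideal of $\slt$. It is proper, hence zero.
\end{proof}

\subsection{Wavevectors of different lengths}

The point source in \eqref{eq:adj} makes $\zeta_t$ singular at $x_t$.

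\begin{lemma}\label{lem:sing}
Put $m_t(k):=P_t(N_k)/|k|^4$. Locally uniformly in $t\in(0,1)$,
\[
\nu\langle\zeta_t,e^{ik\cdot x}\rangle=m_t(k)e^{ik\cdot x_t}+O(|k|^{-3}).
\]
\end{lemma}

\begin{proof}
Take $h=e^{ik\cdot x}$ in \eqref{eq:adj}. The last term is $|k|^2m_t(k)e^{ik\cdot x_t}+O(|k|^{-1})$. Its main part is bounded and has Lipschitz constant $O(|k|)$ in $t$. Suppose that the Fourier coefficients of $\zeta_t$ are $O(|k|^{-r})$, as is the case for $r=-5$. Since $\omega_t$ is smooth, $\langle\zeta_t,B(\omega_t,h)\rangle=O(|k|^{1-r})$. Duhamel's formula then improves $r$ to $\min(r+1,2)$ at earlier times. So we may take $r=2$, and one more use of Duhamel's formula gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg} in case (B)]
\textbf{Step 1 (a dilation-invariant algebra).} Let $h_1=\cs_{a+b}-\cs_{a-b}$ and $h_2=\cs_{2a}-\cs_{2b}$. We have $|a|\ne|b|$ and $|a+b|\neq|a-b|$. So by \eqref{eq:B}, the functions $B(g,g)$, $B(h_1,h_1)$ and $B(h_2,h_2)$ are nonzero multiples of $h_1$, $h_2$ and $h_1(2\,\cdot)$ respectively. Let $\mathcal S$ be the smallest vector space that contains $h_1$ and is closed under $B$. Then $\mathcal S\subseteq\cI$ by \eqref{eq:Yh}. Since $B$ commutes with dilations, $\mathcal S$ is invariant under $h\mapsto h(2\,\cdot)$.

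\textbf{Step 2 (a limiting relation).} Let $y(t)=(a\cdot x_t,b\cdot x_t)$. We claim that there are $t_n\to t_*\in(0,1)$ and $j_n\to\infty$ with $2^{j_n}y(t_n)\to0$ modulo $2\pi$. If the components of $\dot y(t_*)$ are rationally independent for some $t_*$, this follows from the density of irrational lines, because $2^jy(t_*+2^{-j}\tau)=2^jy(t_*)+\tau\dot y(t_*)+o(1)$ for bounded $\tau$. If $x_t$ is constant, then $\sigma_g(x_t)=0$ by Lemma~\ref{lem:rough}, so $y\in\pi\Z^2$. In the remaining case, $\dot x_t$ is nonzero with a fixed rational direction on some interval. By Lemma~\ref{lem:rough}, $\sigma_g$ is tangent to the segment traced by $x_t$. So $\alpha|a|^{-2}\cos y_1+\beta|b|^{-2}\cos y_2$ is constant along it. This forces the segment to lie on a line $y_1\pm y_2\in\pi\Z$, and it then contains a point whose coordinates are dyadic multiples of $\pi$. The claim follows.

Let $h=\sum_k\hat h(k)e^{ik\cdot x}\in\mathcal S$. Its frequencies lie in $\Z a+\Z b$, and $\langle\zeta_{t_n},h(2^{j_n}\cdot)\rangle=0$ by Lemma~\ref{lem:null}. Multiply by $4^{j_n}$ and use Lemma~\ref{lem:sing}. We find that $m=m_{t_*}$ satisfies
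\begin{equation}\label{eq:m}
\sum_k\hat h(k)m(k)=0\quad\text{for all }h\in\mathcal S.
\end{equation}

\textbf{Step 3 (contradiction).} Let $\mathcal M$ be the space of even real-analytic functions on $\R^2\setminus\{0\}$, homogeneous of degree $-2$, that satisfy \eqref{eq:m}. For $m\in\mathcal M$, $h\in\mathcal S$, $i\in\{1,2\}$ and $n=2^j$, apply \eqref{eq:m} to $B(h_i,h(n\,\cdot))$. The term $\sigma_{h(n\cdot)}\cdot\nabla h_i$ contributes $O(n^{-3})$. In the other term, expand $m(nk+l)=n^{-2}m(k)+n^{-3}l\cdot\nabla m(k)+O(n^{-4})$ and use $\sigma_{h_i}(0)=0$. Multiplying by $n^2$ and letting $n\to\infty$, we get
\[
\sum_k\hat h(k)\,(S_i^\top k)\cdot\nabla m(k)=0,\qquad S_i:=D\sigma_{h_i}(0).
\]
So $\mathcal M$ is invariant under differentiation along the linear vector fields $S_i^\top k$.

Identify $\R^2$ with $\mathbb C$. For non-parallel $k,l$, the matrix $|k|^{-2}N_k-|l|^{-2}N_l$ is a nonzero real multiple of $w\mapsto kl\bar w$. The number $(a+b)(a-b)/(ab)=a/b-b/a$ is not real. Hence $S_1,S_2$ are linearly independent symmetric traceless matrices, and they generate $\slt$.

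By \eqref{eq:m} for $h_2$, every $m\in\mathcal M$ has $m(a)=m(b)$. So the analytic function $A\mapsto m(Aa)-m(Ab)$ on $\SL(2,\R)$ vanishes to infinite order at the identity, and therefore everywhere. Composing $A$ with the map $(a,b)\mapsto(2a,b/2)$ and using homogeneity, we obtain $m=0$. Thus $P_{t_*}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg} in case (A) with $|a|\ne|b|$]
If $a\cdot b\neq0$, then (B) holds. So let $a\cdot b=0$, and put $y_1=a\cdot x$, $y_2=b\cdot x$. The product of a sine or cosine of $jy_1$ with a sine or cosine of $ny_2$ is an eigenfunction of $-\Delta$, with eigenvalue $j^2|a|^2+n^2|b|^2$. By \eqref{eq:L}, $L_b$ acts on it as a multiple of $\sin y_2\,\partial_{y_1}$, and the multiple is nonzero unless the eigenvalue is $|b|^2$. The symmetric statement holds for $L_a$.

Apply $L_b$ repeatedly to $\cos y_1$, subtracting the functions already obtained. This shows that $\cos y_1\cos ny_2\in\cI$ for even $n$. Applying $L_a$ in the same way gives $\sin jy_1\sin ny_2\in\cI$ for even $j,n$. In particular, $\cs_{n(a+b)}-\cs_{n(a-b)}\in\cI$ for even $n$. Given $t$, let $n\to\infty$ along even integers with $nx_t\to0$ in $\T^2$. Lemmas~\ref{lem:null} and~\ref{lem:sing} give $P_t(N_{a+b}-N_{a-b})=0$ for every $t\in(0,1)$. This contradicts Lemma~\ref{lem:one}.
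\end{proof}

\subsection{Wavevectors of equal length}

Assume (A) with $|a|=|b|$, and put $\sA:=1+|a|^2\Delta^{-1}$. Then $L_k=-\sigma_k\cdot\nabla\sA$ for $k=a,b$. Both operators are skew for the indefinite form $\langle\sA h,h'\rangle$. Let $\fl$ be the Lie algebra that they generate. Its elements are first-order pseudodifferential operators, each of which shifts frequencies by a bounded amount. The \emph{sector} $j\in\Z$ consists of the functions with frequencies in $\{k:a^\perp\cdot k=j\}$. The operator $L_a$ preserves each sector, and has norm at most $C|j|$ on it.

We need the following description of the Euler equations linearized at $\cs_a$. Its spectral part is known (see \cite{LX} and \cite[Theorem 3.1]{LLS}). A proof is given in Appendix~\ref{a:euler}.

\begin{lemma}\label{lem:euler}
The operator $L_a$ has finitely many eigenvalues $\lambda$ off the imaginary axis. Their spectral projections $\Pi_\lambda$ have finite rank and smooth kernels, and involve finitely many sectors. With $\Pi_c:=1-\sum_\lambda\Pi_\lambda$, we have as $|\tau|\to\infty$
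\[
\|e^{\tau L_a}\Pi_c\|_{L^2\to L^2}=o(|\tau|),\qquad\|e^{\tau L_a}\Pi_c\|_{H^1\to H^1}=O(|\tau|).
\]
\end{lemma}

Let $\mathcal D$ be the finite set consisting of $0$ and the numbers $\operatorname{Im}(\lambda-\lambda')$. Define the real finite-rank operator
\[
\Theta(L):=\tfrac12\sum_\lambda\big[[\Pi_\lambda L\Pi_\lambda,L_a],L_a\big].
\]
It vanishes unless some $\lambda$ has a nontrivial Jordan block.

\begin{lemma}\label{lem:growth}
Let $L\in\fl$, and let $\mathcal F(\tau)=\sum_i\langle\zeta_i,e^{-\tau L_a}Le^{\tau L_a}h_i\rangle$ be a finite sum with $\zeta_i\in L^2$ and $h_i\in H^1$. Suppose that $\mathcal F$ is polynomially bounded on $\R$. Then, up to $o(\tau^2)$, it is a linear combination of functions $\tau^ne^{i\beta\tau}$ with $\beta\in\mathcal D$, in which $\tau^2$ has the coefficient $\sum_i\langle\zeta_i,\Theta(L)h_i\rangle$.
\end{lemma}

\begin{proof}
Insert $1=\Pi_c+\sum_\lambda\Pi_\lambda$ on both sides of $L$. The term containing $\Pi_cL\Pi_c$ is $o(\tau^2)$ by Lemma~\ref{lem:euler}. Group the other terms as $\sum_re^{r\tau}\mathcal F_r(\tau)$. Here $r=\operatorname{Re}\lambda$ for $\Pi_cL\Pi_\lambda$, $r=-\operatorname{Re}\lambda'$ for $\Pi_{\lambda'}L\Pi_c$, and $r=\operatorname{Re}(\lambda-\lambda')$ for $\Pi_{\lambda'}L\Pi_\lambda$. Each $\mathcal F_r$ is polynomially bounded on $\R$. It involves only finitely many sectors, so it is entire of exponential type. Such a function cannot decay exponentially on a half-line unless it is zero, since otherwise its logarithmic integral would diverge \cite[Lecture 16]{Lev}. Considering the largest and the smallest $r$ with $\mathcal F_r\ne0$, we see that $\mathcal F_r=0$ for $r\ne0$. The remaining function $\mathcal F_0$ contains only blocks $\Pi_{\lambda'}L\Pi_\lambda$ with $\operatorname{Re}\lambda=\operatorname{Re}\lambda'$, and it has the stated form.
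\end{proof}

When the tracer is at rest, we must show that Jordan blocks cannot imitate the growth of the Jacobian. This is the purpose of the next lemma, whose proof ends the section.

\begin{lemma}\label{lem:algebra}
If $\alpha\beta\ne0$, the Lie algebra generated by the pairs $(L_a,\alpha N_a)$ and $(L_b,\beta N_b)$ contains a pair $(L,N)$ with $\Theta(L)=0$ and $\tr(NN_a)\ne0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg} in case (A) with $|a|=|b|$]
Since $\Delta\cs_k$ is a multiple of $\cs_k$, \eqref{eq:Yh} shows that $Y_k:=(L_k\omega,\sigma_k)\in\cI$ for $k=a,b$. Let $Y=(L\omega,\sigma)$ lie in the Lie algebra generated by $Y_a,Y_b$. Let $\phi_\tau=\id+\tau\sigma_a$ be the flow of $\sigma_a$. For $t\in(0,1)$ we claim that
\begin{equation}\label{eq:conj}
\langle\zeta_t,e^{-\tau L_a}Le^{\tau L_a}\omega_t\rangle=-\ell_t(\phi_\tau^*\sigma)\quad\text{for all }\tau\in\R .
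\end{equation}
Indeed, $\zeta_t\in L^2$ by Lemma~\ref{lem:sing}. On sector $j$, the operator $e^{\tau L_a}$ has norm at most $Ce^{C|\tau|+C|j||\operatorname{Im}\tau|}$ on $L^2$, and $1+|j\tau|$ times such a bound on $H^1$. As $\omega_t$ is analytic, the left side of \eqref{eq:conj} is holomorphic in a strip about $\R$. The right side is entire. Their derivatives at $\tau=0$ agree, by Lemma~\ref{lem:null} applied to the iterated brackets of $Y_a$ with $Y$. This proves \eqref{eq:conj}.

We have $D\phi_\tau=\id+\tau|a|^{-2}\cs_aN_a$, $N_a^2=0$ and $N_aNN_a=\tr(NN_a)N_a$. So the right side of \eqref{eq:conj} equals
\begin{equation}\label{eq:tau2}
\tau^2|a|^{-4}\cs_a(x_t)^2\,\tr\big(D\sigma(\phi_\tau(x_t))N_a\big)\,P_t(N_a)+O(1+|\tau|).
\end{equation}
We compare this with Lemma~\ref{lem:growth}. Two linear combinations of functions $\tau^ne^{i\beta\tau}$, $\beta\in\R$, that differ by $o(\tau^2)$ have the same terms with $n\geq2$.

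Suppose that $a\cdot x_t$ is not constant, and take $Y=Y_b$. The trace in \eqref{eq:tau2} is a nonzero multiple of $\cos(b\cdot x_t+\beta_t\tau)$, where $\beta_t=|a|^{-2}(a^\perp\cdot b)\sin(a\cdot x_t)$. On some interval of times we have $\beta_t\notin\mathcal D$ and $\cs_a(x_t)\ne0$. On that interval $P_t(N_a)=0$.

Otherwise, by Lemma~\ref{lem:one}, $x_t=x$ is a common zero of $\sigma_a$ and $\sigma_b$. The pairs $(L,D\sigma(x))$ then form a Lie algebra as in Lemma~\ref{lem:algebra}. Choose $Y$ with $\Theta(L)=0$ and $\tr(D\sigma(x)N_a)\ne0$. Comparing the coefficients of $\tau^2$ gives $P_t(N_a)=0$ for all $t\in(0,1)$. Both cases contradict Lemma~\ref{lem:one}.
\end{proof}

The following argument is in the spirit of the theory of finitary Lie algebras \cite{BS}, but it uses only the theorems of Cartan and Lie.

\begin{proof}[Proof of Lemma~\ref{lem:algebra}]
Let $\mathcal V$ be the space of real smooth functions supported in finitely many sectors, modulo $\ker\sA$. The form $(h,h'):=\langle\sA h,h'\rangle$ is nondegenerate on $\mathcal V$ and has a finite negative index $n_-$. So a \emph{neutral} subspace, one on which the form vanishes, has dimension at most $n_-$. The operators in $\fl$ and the $\Pi_\lambda$ vanish on $\ker\sA$, so they descend to $\mathcal V$ or its complexification. Moreover, $\Theta(L)=0$ if and only if it vanishes on $\mathcal V$. We regard all operators as acting on $\mathcal V$.

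\textbf{Step 1: $\fl$ has no nonzero finite-dimensional invariant subspace.} Suppose it has one. Represent its elements by functions with no frequencies on the circle $O=\{|k|=|a|\}$, and let $\Sigma$ be the union of their Fourier supports. We may assume that $a^\perp\cdot b>0$. Let $j\ge0$ be the maximum of $a^\perp\cdot k$ on $\Sigma$, and let $\Sigma_j$ be the set where it is attained. By \eqref{eq:L} and invariance under $L_b$, each $k\in\Sigma_j$ is parallel to $b$ or has $k+b\in O$. So $\Sigma_j$ is finite.

If $j>0$, let $k_-$ and $k_+$ be the first and last points of $\Sigma_j$ on some chain $k+\Z a$. Invariance under $L_a$ forces $k_--a\in O$ and $k_++a\in O$. These points are at least $2|a|$ apart, so the chain lies on a line through the origin, contrary to $j>0$. If $j=0$, then each $k\in\Sigma$ is parallel to $a$, and the argument above applies to both $b$ and $-b$. Thus $k\pm b\in O$, which forces $k=0$, again a contradiction.

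\textbf{Step 2: the closure of $\fl$.} Call a finite sum $X\mapsto\sum_i(Xh_i,h_i')$ a \emph{coefficient}. Let $\bar\fl$ be the space of operators on $\mathcal V$ annihilated by every coefficient that annihilates $\fl$. Its elements are skew. Composing a coefficient with the bracket by a skew operator gives a coefficient. Using this twice shows that $\bar\fl$ is a Lie algebra. If a coefficient annihilates $\fl$, the corresponding function $\mathcal F$ in Lemma~\ref{lem:growth} is entire with zero Taylor series. Hence $\Theta(L)\in\bar\fl$ for all $L\in\fl$.

Let $\mathfrak f$ be the ideal of finite-rank elements of $\bar\fl$. For $X\in\mathfrak f$, the map $L\mapsto\tr(XL)$ is a coefficient. Therefore
\[
\mathfrak r:=\{X\in\mathfrak f:\tr(XL)=0\text{ for all }L\in\fl\}
\]
is trace-orthogonal to all of $\bar\fl$, and is an ideal of $\bar\fl$.

\textbf{Step 3: $\mathfrak r=0$.} First let $\mathfrak n\subseteq\mathfrak f$ be an ideal of $\bar\fl$, each finite subset of which generates a nilpotent associative algebra. We show that $\mathfrak n=0$. Let $\mathcal A$ be one of these algebras, with $\mathcal A^d\ne0=\mathcal A^{d+1}$. The spaces $\mathcal A^i\mathcal V$ decrease strictly for $1\le i\le d+1$. By skewness they are neutral for $2i>d$. So $d\le2n_-$. As this bound is uniform, the algebra $\mathcal A$ generated by all of $\mathfrak n$ is nilpotent. If it were nonzero, the last nonzero space $\mathcal A^d\mathcal V$ would be neutral and $\fl$-invariant, contradicting Step 1.

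A finite subset of $\mathfrak r$ generates a Lie algebra that acts faithfully on a finite-dimensional nondegenerate subspace containing the ranges of its elements. Its trace form vanishes, so it is solvable by Cartan's criterion. By Lie's theorem, the previous paragraph applies to $[\mathfrak r,\mathfrak r]$. Thus $\mathfrak r$ is abelian. For $X\in\mathfrak r$ and $L\in\bar\fl$, the operator $X'=[X,L]$ commutes with $X$, so $\tr (X')^n=\tr[X,L(X')^{n-1}]=0$ for all $n\geq1$. Hence $[\mathfrak r,\bar\fl]$ is spanned by commuting nilpotent operators, and it vanishes too. So the range of any $X\in\mathfrak r$ is $\fl$-invariant, and $X=0$ by Step 1.

\textbf{Step 4: conclusion.} Let $\fl_0$ be the set of $L$ for which $(L,0)$ lies in the Lie algebra of pairs. It is an ideal of $\fl$ of codimension at most three. By Step 3, the space
\[
\mathfrak j:=\{X\in\mathfrak f:\tr(XL)=0\text{ for all }L\in\fl_0\}
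\]
has dimension at most three. Since $[\fl,\mathfrak j]\subseteq\mathfrak j$, the sum of the ranges of its elements is $\fl$-invariant. By Step 1, $\mathfrak j=0$.

Suppose the lemma is false. Then $\tr(NN_a)$ is a linear function of $\Theta(L)$. So it defines a nonzero functional on the finite-dimensional space $\fl/\ker\Theta$, and this functional vanishes on $\fl_0$. The form $\tr(\Theta(L)L')=\tr(L\,\Theta(L'))$ is nondegenerate on $\fl/\ker\Theta$ by Step 3. Hence the functional is $L'\mapsto\tr(\Theta(L)L')$ for some $L\in\fl$. Then $\Theta(L)$ is a nonzero element of $\mathfrak j$, a contradiction.
\end{proof}

\appendix

\section{\textit{A priori} bounds}\label{a:bounds}

\begin{proof}[Proof of Proposition~\ref{prop:bounds}]
(a) It\^o's formula gives
$\dif\|\omega\|^2\le(-\frac32\nu\|\omega\|_{H^1}^2+C)\,\dif t+\dif M$,
where $M$ is a martingale with $\dif\langle M\rangle\le C\|\omega\|^2\,\dif t$. The first bound follows. For small $\eta$, the process $r\mapsto\exp\big(\eta e^{-\nu(t-r)}(\|\omega_r\|^2-C)\big)$ is a supermartingale on $[0,t]$, which gives the second. The third follows from the exponential martingale inequality and the Gaussian tail of $\sup_{t\le T}|W_t|$.

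(b) The product estimate gives $|\langle B(h,h),h\rangle_{H^r}|\le C\|h\|_{H^{1/2}}\|h\|_{H^r}\|h\|_{H^{r+1}}$. After interpolation with $L^2$, this is subquadratic in $\|h\|_{H^{r+1}}$. So \eqref{eq:bar} yields
\[
\frac{\dif}{\dif t}\|\bar\omega\|_{H^r}^2+\nu\|\bar\omega\|^2_{H^{r+1}}\le C\cE_T^{C(r)}.
\]
Since $\|\bar\omega\|_{H^{r+1}}\ge\|\bar\omega\|_{H^r}^{1+1/r}\|\bar\omega\|^{-1/r}$, the smoothing bound follows. For small $\alpha$ we have $\|\nabla u\|_{C^\alpha}\le C\|\omega\|_{H^1}^{1-2\alpha}\|\omega\|_{H^2}^{2\alpha}$. H\"older's inequality then gives $\int_0^T\|\nabla u\|^{4/3}_{C^\alpha}\,\dif t\le C\cE_T^{2/3+C\alpha}\le C\cE_T$.

For analyticity we may restart at a positive time, and so assume $\omega_0\in H^5$. The function $\bar\omega_t(\cdot+ty)$ solves a semilinear heat equation whose coefficients are entire in $y\in\mathbb C^2$. By the Picard iteration used in Lemma~\ref{lem:holo}, it is holomorphic for small $y$. So $\omega_t$ is analytic.

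(c) For fixed $W$, Gr\"onwall's inequality applied to \eqref{eq:bar} bounds $\cE_T$ along the sequence. Since $u_0^n\to u_0$ in $L^2$, the energy estimate for $u^n-u$ gives $u^n\to u$ in $C([0,T];L^2)$. Both claims follow by interpolation with (b).
\end{proof}

\section{The Euler equations linearized at a plane wave}\label{a:euler}

A Pontryagin space is a Hilbert space with a Hermitian form given by a bounded invertible operator and having finite negative index. We use two classical facts about a bounded operator that is self-adjoint for such a form \cite[Chapter IX]{Bog}. Its nonreal spectrum consists of finitely many eigenvalues of finite algebraic multiplicity. If the negative index is nonzero, then the operator has an eigenvector.

\begin{proof}[Proof of Lemma~\ref{lem:euler}]
On sector $j$ we have $L_a=-ij|a|^{-2}U\sA$, where $U:=\sin(a\cdot x)$. If $|j|>|a|^2$, then $\sA\ge(1+|a|^2)^{-1}$ on the sector. The group preserves $\langle\sA h,\bar h\rangle$, so it is uniformly bounded on these sectors. It is trivial for $j=0$. The other sectors split into finitely many invariant chains of frequencies $k+na$, $n\in\Z$. Fix one. On it $\sA$ is diagonal, with entries $\sA_n=1+O(n^{-2})$. The chain lies on a line that misses the origin, so $\sA_n$ vanishes for at most two values of $n$, and these are adjacent. The operator $U\sA$ is self-adjoint on the quotient of the chain by $\ker\sA$, which is a Pontryagin space.

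\textbf{Step 1 (no real eigenvalues).} Suppose that $U\sA h=ch$ modulo $\ker\sA$, with $c$ real. We show that $q:=\sA h$ vanishes. Its coefficients satisfy $\sA_n(q_{n-1}-q_{n+1})=2icq_n$. Let $|c|<1$. For large $|n|$, this recurrence is a summable perturbation of one with two distinct characteristic roots of modulus one. Since $q_n\to0$, we get $q_n=0$ for large $|n|$. The recurrence propagates this inward from both sides, up to and including the zeros of $\sA_n$. So $q=0$.

Let $c\ge1$; the case $c\le-1$ is symmetric. Changing $h$ by an element of $\ker\sA$, we may assume $U\sA h=ch$. With $\psi=-|a|^2\Delta^{-1}h$, this reads $(c-U)h=-U\psi$. Hence
\[
\int|\nabla\psi|^2+\frac{|a|^2U}{c-U}|\psi|^2=0,
\]
where both terms are integrable. If we replace $c$ by $c'>c$, the left side becomes
\[
\int(c'-U)^2\Big|\nabla\frac{\psi}{c'-U}\Big|^2\ge |a|^{-2}\|a^\perp\cdot\nabla\psi\|^2=j^2|a|^{-2}\|\psi\|^2.
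\]
Letting $c'\downarrow c$ gives $\psi=0$.

\textbf{Step 2 (the $L^2$ bound).} The nonreal eigenvalues $c$ of $U\sA$ give the eigenvalues $\lambda$. Their root vectors, and those of the adjoint, are smooth, because $U-c$ does not vanish and $\sA-1$ gains two derivatives. In the quotient, the spectral subspace of the real spectrum is again a Pontryagin space. It contains no eigenvector by Step 1, so the form is positive definite on it and defines an equivalent norm. The group $e^{\tau L_a}$ is unitary there. Summing over chains and sectors,
\begin{equation}\label{eq:Abound}
\sup_\tau\|\sA e^{\tau L_a}\Pi_c\|_{L^2\to L^2}<\infty .
\end{equation}
It remains to bound the finitely many Fourier coefficients of $e^{\tau L_a}\Pi_ch$ on which $\sA$ vanishes. The $\tau$-derivative of each is the inner product of a fixed vector with an orbit of the unitary group above. This group has no invariant vectors. So the coefficient is $o(|\tau|)\|h\|$, by the mean ergodic theorem applied to the fixed vector.

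\textbf{Step 3 (the $H^1$ bound).} Let $\|h\|_{H^1}\le1$ and $h_\tau=e^{\tau L_a}\Pi_ch$. The derivative $a^\perp\cdot\nabla$ commutes with the group and with $\Pi_c$, so we only need to treat $\partial:=a\cdot\nabla$. We have
\[
\frac{\dif}{\dif\tau}\partial h_\tau=L_a\partial h_\tau-\cs_a\,a^\perp\cdot\nabla\sA h_\tau .
\]
The last term is bounded in $L^2$ by \eqref{eq:Abound}. Duhamel's formula and \eqref{eq:Abound} give $\|\sA\Pi_c\partial h_\tau\|=O(|\tau|)$. The projection $1-\Pi_c$ and the orthogonal projection onto $\ker\sA$ have smooth kernels. So the corresponding parts of $\partial h_\tau$ are bounded by $C\|h_\tau\|=o(|\tau|)$. Together these bounds give $\|\partial h_\tau\|=O(|\tau|)$.
\end{proof}

\end{document}
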